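# Hyperbolic dimension and Julia sets of Minkowski dimension less than two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a rational map without parabolic cycles or rotation domains. We prove that if the upper Minkowski (equivalently, packing) dimension of its Julia set is less than two, then the hyperbolic, Hausdorff and Minkowski dimensions all coincide. Nothing is assumed about the critical orbits.

This follows from a version of the Bishop–Jones theorem for rational maps: under a very weak porosity condition, the critical exponent of the Poincaré series equals the hyperbolic dimension. The main step is a bound on the complexity of an orbit in the Fatou set that does not depend on the length of the orbit.

## 1. Introduction

Let $f$ be a rational map of degree at least two, with Julia set $J$ and Fatou set $F$. The *hyperbolic dimension* [Sh] of $f$ is the supremum of the Hausdorff dimensions of the compact invariant subsets of $J$ on which $f$ is expanding. It is related to the Hausdorff and Minkowski dimensions of $J$ by
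$$\dim_{\rm hyp}(f)\le \dim_{\rm H}J\le \underline{\dim}_{\rm M}J\le\overline{\dim}_{\rm M}J. \tag{1.1}$$
The last term is also the packing dimension, since every relatively open subset of $J$ is mapped onto $J$ by an iterate.

Avila and Lyubich [AL2] showed that the first inequality can be strict. Their examples have positive area. Rempe-Gillen [R], in his study of the same quantities for entire functions, singled out the following problem.

**Question 1.1.** Is there a rational map with $\dim_{\rm hyp}(f)<\dim J<2$?

For finitely generated Kleinian groups there is no such gap. The critical exponent is the dimension of the conical limit set, and it is the Minkowski dimension of the whole limit set whenever the latter has zero area [BJ, Bi]. Avila and Lyubich suggest in [AL2] that rational maps may behave in the same way.

Equality in (1.1) has been established under various conditions on the critical orbits. These include summability [GS] and backward contraction [RS], as well as the case of Feigenbaum and related maps with Julia sets of zero area [AL1]. Our result needs no condition of this kind.

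**Theorem 1.2 (No gap below dimension two).** *Let $f$ be a rational map without parabolic cycles or rotation domains. If $\overline{\dim}_{\rm M}J<2$, then all four dimensions in (1.1) are equal.*

The map may have any number of recurrent critical points, and their orbits may be dense in $J$.

For these maps, Theorem 1.2 answers Question 1.1 in the negative if "dim" means Minkowski or packing dimension. For Hausdorff dimension, which is what is meant in [R], our answer is incomplete. An example in this class would have packing dimension two, and would even violate Definition 1.3 below. We do not exclude this possibility, and we do not treat parabolic cycles or rotation domains.

### Poincaré series

For $z\in F$ outside the closure of the postcritical set, let $\delta(f,z)$ be the infimum of all $t$ for which
$$\sum_{n\ge1}\ \sum_{f^n(w)=z}|Df^n(w)|^{-t}<\infty .$$
(In the introduction we use the spherical metric.) For $t>\dim_{\rm hyp}(f)$, the inner sums are known to grow subexponentially [P2]. This does not give convergence.

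**Definition 1.3.** The set $J$ is *logarithmically porous* if there are $\beta>1$ and $C>0$ such that, for $0<\eta<1/2$, every disk of radius $C(\log 1/\eta)^{-\beta}$ contains a disk of radius $\eta$ lying in $F$.

So the holes may be almost exponentially smaller than the disk. If $\overline{\dim}_{\rm M}J<2$, then the $\eta$-neighborhood of $J$ has area $O(\eta^\alpha)$ for some $\alpha>0$. Hence $J$ has zero area and is logarithmically porous, and Theorem 1.2 is a special case of the following.

**Theorem 1.4 (Poincaré exponent and hyperbolic dimension).** *Suppose that $f$ has no parabolic cycles or rotation domains and that $J$ is logarithmically porous. Set $\delta:=\dim_{\rm hyp}(f)$.*

*(a) We have $\delta(f,z)=\delta$ for all $z\in F$ outside the closure of the postcritical set.*

*(b) There is $C$ such that, for small $\eta$,*
$$\operatorname{area}\{z:0<\operatorname{dist}(z,J)<\eta\}\le \eta^{2-\delta}(\log 1/\eta)^C .$$

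*(c) Either $J$ has positive area, or all dimensions in (1.1) are equal. In both cases the Minkowski dimension of $J$ exists and equals its Hausdorff dimension.*

### Some remarks about the proof

Next to each small disk in $F$, we look for a disk of almost the same size that is mapped with bounded degree over a fixed piece of $J$. If the postcritical set is not dense in $J$, Koebe's theorem provides one. In general we need a part of $J$ that the orbit of the small disk avoids. Theorem 4.1 shows that the orbit of a disk of radius $r$ meets at most $(m\log 1/r)^C$ of the exponentially many pullbacks of depth $m$ of a fixed disk.

The difficulty is that this orbit can be arbitrarily long in terms of $r$, because of cycles that are nearly parabolic. We divide it into $O(\log 1/r)$ pieces and study the hyperbolic metric on its complement. Each piece either stays next to earlier points of the orbit, or drifts under an iterate that is close to the identity. Porosity serves only to bound the length of such a drift.

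The use of the Gauss–Bonnet theorem to bound the total effect of the critical values, independently of time, is due to Ye [Y]; see also [PRW, DPU]. We also use a lemma of Benjamini and Schramm [BS] and a theorem of Lyons and Sullivan [LS]. The step from holes to Minkowski dimension is Bishop's [Bi], as adapted to Julia sets in [GS].

### Structure of the article

Section 2 contains the hyperbolic estimates, and Section 3 treats iterates close to the identity. Section 4 proves the bound on the complexity of orbits. Theorem 1.4 is deduced in Section 5.

### Basic notation

From now on, distances and derivatives are Euclidean unless stated otherwise. The disk of radius $r$ around $z$ is $\mathbb D(z,r)$. If $E$ is a disk, $tE$ is the concentric disk $t$ times as large. We write $a\lesssim b$ for $a\le Cb$, and $a\asymp b$ if also $b\lesssim a$. Constants never depend on the orbit under consideration.

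Limits are taken along a fixed non-principal ultrafilter. We freely use Koebe's theorem, and its analogue for proper maps of bounded degree between simply connected domains.

## 2. The hyperbolic metric on the complement of an orbit

**Standing Assumption 2.1.** The map $f$ has degree $d$ and satisfies the hypotheses of Theorem 1.4. We replace it by a conjugate of an iterate, so that all attracting cycles are fixed points and $\infty$ is one of them. This does not affect our claims.

Choose an open set $T$ with $\overline T\subset F$ and $f(\overline T)\subset T$ that contains the attracting fixed points, the poles, and the critical points in $F$. Then $X:=\hat{\mathbb C}\setminus T$ is a compact, backward invariant neighborhood of $J$ in $\mathbb C$. The set $X\cap F$ does not meet the closure of the postcritical set. An *orbit* will always be a finite sequence $x_0,\dots,x_n$ in $X\cap F$ with $f(x_j)=x_{j+1}$.

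If $z\in X\cap F$, its last iterate in $X$ lies in the compact subset $X_0:=X\cap f^{-1}(\overline T)$ of $F$. For $w\in X_0$ and $q\geq1$, the hyperbolic distance in $F$ between $w$ and $f^q(w)$ is bounded below. Since $f$ does not increase this distance,
$$|f^q(z)-z|\gtrsim \operatorname{dist}(z,J)\qquad(z\in X,\ q\ge1). \tag{2.1}$$

Fix a set $Z$ of two finite points of $T$. Call a set *tiny* if it lies in a disk of radius $r_0$ centered in $X$. Here $r_0$ is so small that these disks avoid $Z$, $f(\overline T)$ and the poles, and contain at most one critical value. Induction and the maximum principle give the following.

**(2.2)** If the images of a Jordan curve under $f^l$, $0\le l<q$, are all tiny, then $f^q$ has no poles inside the curve.

For a finite set $P\subset\mathbb C$, let $Y_P:=\mathbb C\setminus(P\cup Z)$. Denote its hyperbolic density (of curvature $-1$) and area by $\rho_P$ and $\operatorname{area}_P$. For $x\in P$, let $R_P(x)$ be the distance from $x$ to the other points of $P\cup Z$.

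Suppose that $|z-x|\asymp\operatorname{dist}(z,P\cup Z)\asymp R_P(x)$. Comparison with a disk and with a thrice-punctured sphere shows that $\rho_P(z)\asymp1/R_P(x)$, and that the injectivity radius at $z$ is bounded below. It also shows that the hyperbolic disk of radius $\Lambda$ around $z$ lies in $\mathbb D(x,C(\Lambda)R_P(x))$.

Let $P^+$ be the union of $P$, $f(P)$, $f(Z)$ and the critical values. Then $f^{-1}(Y_{P^+})\subset Y_P$ covers $Y_{P^+}$. We define the *loss* and the *gain* by
$$u:=\log\frac{\rho_{P^+}}{\rho_P}\ge0,\qquad g:=\log\frac{f^*\rho_{P^+}}{\rho_P}\ge0 .$$
The derivative of $f$ at $z$ in the metric $\rho_P$ is $e^{g(z)-u(f(z))}$. By the Gauss–Bonnet theorem,
$$\int(e^{2u}-1)\,d\operatorname{area}_P=2\pi\,\#(Y_P\setminus Y_{P^+}). \tag{2.3}$$
If $P$ is an orbit, this is at most $C_0:=2\pi(2d+1)$.

A new puncture $v$ very close to some $x\in P$ uses up its share of (2.3) near $x$. Indeed, comparing $Y_{P^+}$ with $\mathbb C\setminus\{x,v\}$ and $Y_P$ with a punctured disk gives:

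**(2.4)** If $0<|v-x|\le tR_P(x)$, then $\mathbb D(x,\sqrt t\,R_P(x))$ contributes at least $2\pi-o(1)$ to (2.3), as $t\to0$.

**Lemma 2.2 (Harnack inequality).** *For every $\Lambda$ there are $\varepsilon,C>0$ with the following property. Let $Y'\subset Y$ be hyperbolic domains and $h:=\log(\rho_{Y'}/\rho_Y)$. If $h(z)\le\varepsilon$, then the hyperbolic disk of $Y$ of radius $\Lambda$ around $z$ lies in $Y'$, and $h\le Ch(z)$ on this disk.*

*Proof.* Lift the inclusion to a self-map of the unit disk. By the Schwarz–Pick lemma for derivatives [Be], $1-e^{-h}$ changes by at most a factor $2e^{2t}$ along a path of $Y'$-length $t$. So $h\le Ch(z)$ along any path from $z$ of $Y$-length at most $\Lambda$, for as long as $h\le1$. If $C\varepsilon<1$, this continues to the end of the path, which stays in $Y'$ by completeness. ∎

In particular, if $E$ is an embedded hyperbolic disk of definite radius around $z$, then
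$$\min(1,u(z))\lesssim\int_E(e^{2u}-1)\,d\operatorname{area}_P. \tag{2.5}$$

**Lemma 2.3 (Total loss).** *Let $P$ be an orbit. For $x\in P$, let $e(x)$ be the contribution of $\mathbb D(x,R_P(x)/2)$ to (2.3), so that $\sum e(x)\le C_0$.*

*(a) If $e(x)$ is small enough, then $\mathbb D(x,R_P(x)/4)$ contains no point of $P^+$ other than $x$, and $u\lesssim e(x)$ on this disk.*

*(b) Suppose that the Borel sets $A_j,\dots,A_{j'}$ are pairwise disjoint, and that $f$ maps each bijectively onto the next. Then $\operatorname{area}_P(A_{j'})\ge\operatorname{area}_P(A_j)-C_0$.*

*Proof.* (a) By (2.5), $u\lesssim e(x)$ on the boundary circle. Lemma 2.2 and (2.4) exclude new punctures inside. Hence $u$ is subharmonic in the punctured disk, and it tends to zero at $x$.

(b) We have $\operatorname{area}_P(A_i)\le\operatorname{area}_{P^+}(A_{i+1})$. Sum over $i$ and use (2.3). This is the argument of [Y]. ∎

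**Proposition 2.4 (Pullbacks of an isolated end point).** *For every $\theta'>0$ there is $\theta>0$ with the following property. Let $P=\{x_0,\dots,x_n\}$ be an orbit, and let $U_j\ni x_j$ be the pullbacks of $\mathbb D(x_n,\theta R_P(x_n))$. Then $U_j\subset\mathbb D(x_j,\theta'R_P(x_j))$ for all $j$.*

*In particular, for small $\theta'$ the $U_j$ are pairwise disjoint Jordan domains, and $f^n:U_0\to U_n$ has bounded degree.*

*Proof.* Call $j$ exceptional if $e(x_j)$ is too large for Lemma 2.3(a). There are boundedly many such $j$. So it suffices to carry the statement backwards, for all $\theta'$, across one run of non-exceptional times and across one exceptional time.

Let $j$ be non-exceptional, and let $V\subset\mathbb D(x_j,R_P(x_j)/4)$ be a Jordan domain containing $x_j$. Its pullback to $x_{j-1}$ is univalent and contains no other puncture of $Y_P$. The $\rho_P$-length of the boundary grows by at most $e^{Ce(x_j)}$. Along a run, it therefore grows by at most $e^{CC_0}$. Small circles around a puncture are short, and short curves surrounding only one puncture are close to it. This proves the first step.

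Now suppose that the statement holds down to time $j$. Fix a small $\theta_1$ for which it gives disjoint tiny sets, and let $U$ be the corresponding pullback at time $j-1$. It is a Jordan domain, mapped with bounded degree. It contains no point of $P\cup Z$ other than $x_{j-1}$ and possibly $x_n$. It does not contain the closure of $\mathbb D(x_n,\theta_1R_P(x_n))$, since this tiny disk would then contain an attracting periodic point.

Hence $\operatorname{dist}(x_{j-1},\partial U)\le2R_P(x_{j-1})$. The statement at time $j-1$ follows by taking $\theta$ much smaller than $\theta_1$. ∎

## 3. Iterates close to the identity

We say that $f^q$ is *$\varepsilon$-close to the identity* on $\mathbb D(z,r)$ if $|f^q-\operatorname{id}|\le\varepsilon r$ there. The following lemma resembles the Fatou–Shishikura inequality: among many cycles of such disks, one can be enlarged.

**Lemma 3.1 (Enlarging a cycle of disks).** *For every $K>1$ there is $N$ such that the following holds for every $\varepsilon'>0$ and all sufficiently small $\varepsilon$.*

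*Let $f^q$ be $\varepsilon$-close to the identity on each of the disks $E_i=\mathbb D(a_i,4r_i)$, $1\le i\le N$. Suppose that the sets $f^l(E_i)$, $0\le l<q$, are pairwise disjoint subsets of $X$ of diameter at most $\varepsilon$. Set $r_{i,l}:=r_i|Df^l(a_i)|$. Then, for some $i$ and $l$, the map $f^q$ is $\varepsilon'$-close to the identity on $\mathbb D(f^l(a_i),Kr_{i,l})$.*

*Proof.* Let $P$ consist of the points $f^l(a_i)$ and $f^l(a_i+r_i)$, and set $y_{i,l}:=f^l(a_i-r_i)$. Then $R_P(f^l(a_i))\asymp r_{i,l}$. Each point of $f(P)\setminus P$ is within $4\varepsilon r_i$ of some $a_i$ or $a_i+r_i$. So (2.3)–(2.5) give, for small $\varepsilon$,
$$\sum_{i,l}\min(1,u(y_{i,l}))\le C,$$
with $C$ independent of $N$.

We now use [BS, Lemma 2.3]. It states that for each $\tau\in(0,1)$ there is $s$ such that at least nine tenths of the points $x$ of any finite planar set have the following property. If $R$ is the distance from $x$ to its nearest neighbor, then all but $s$ of the points in $\mathbb D(x,R/\tau)$ lie in one disk of radius $\tau R$.

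Take $\tau$ small in terms of $K$. For large $N$, we can choose $i$ and $l$ such that $x=f^l(a_i)$ has this property and
$$\sum_{l'}u(y_{i,l'})\le 4C/N. \tag{3.1}$$
Write $r=r_{i,l}$ and $y=y_{i,l}$. There is a circle $\gamma$ around $x$, of radius between $2Kr$ and $3Kr$, and a path from $y$ to $\gamma$, whose total $\rho_P$-length is at most a constant $\Lambda=\Lambda(K)$.

Near $y$, the map $f^q$ has an inverse branch $\varphi$ with $|\varphi-\operatorname{id}|\lesssim\varepsilon r$. Pull back a path from $y$ of length at most $\Lambda+1$, one step at a time. Each pullback starts at, or very close to, one of the points $y_{i,l'}$. For large $N$, Lemma 2.2 and (3.1) show inductively that each pullback avoids $P^+$ and has length at most $2(\Lambda+1)$. In particular, each pullback is tiny.

So $\varphi$ continues along all such paths, with values within $C(\Lambda)r$ of $x$. By the three circles theorem in the universal cover, $|\varphi-\operatorname{id}|=o(r)$ near $\gamma$ as $\varepsilon\to0$.

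Inverse branches with overlapping images coincide, so $\varphi$ is single-valued on $\gamma$. Thus $\varphi(\gamma)$ is a Jordan curve close to $\gamma$, on which $|f^q-\operatorname{id}|=o(r)$. By (2.2) and the maximum principle, the same bound holds inside it. ∎

**Proposition 3.2 (Slow orbits).** *Given $c,\sigma>0$, there are $\varepsilon,C>0$ with the following property. Let $x_0,\dots,x_{(N+3)p}$ be an orbit with $N\ge1/\varepsilon$, and set $t_j:=|x_{j+p}-x_j|$. Suppose that, for all $j\le(N+2)p$:*

*(i) $f^p$ is univalent on $\mathbb D(x_j,t_j/\varepsilon)$, and $|Df^p(x_j)-1|\le\varepsilon$;*

*(ii) $|x_j-x_{j'}|\ge ct_j$ for $j'\ne j$.*

*Let $j<Np$ and $m\le p$. Then $x_j$ is joined to one of $x_0,\dots,x_{p-1}$ by a connected union of disks $E_1,E_2,\dots$ such that $f^p$ is univalent on $4E_k$ and*
$$f^p(E_k)\subset2E_k,\qquad\operatorname{diam}f^m(2E_k)\le\sigma,\qquad\operatorname{diam}f^m(E_k)\le Ck^{-\beta}.$$

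*Proof.* Here $o(1)$ refers to $\varepsilon\to0$. Let $\varrho(z)$ be the radius of the largest disk around $z$ on which $f^p$ is holomorphic and injective. This function is $1$-Lipschitz and bounded on $X$, and $t_j\le\varepsilon\varrho(x_j)$.

By Koebe's theorem, $f^p$ maps $\mathbb D(x_j,\varrho(x_j)/4)$ into $\mathbb D(x_j,\varrho(x_j))$. So, for $0\le l\le p$, the map $f^p$ is univalent on the image of the first disk under $f^l$. Applying this with $l$ and then with $p-l$, we obtain
$$\varrho(x_{j+l})\asymp\varrho(x_j)\,|Df^l(x_j)|. \tag{3.2}$$

Let $\Gamma_j$ consist of the points $x_{j'}$ with $j'\equiv j\pmod p$ and $j'\le(N+2)p$. Successive steps along $\Gamma_j$ differ by a factor $1+o(1)$, so $t_j=o(\operatorname{diam}\Gamma_j)$.

Set $\varrho_j':=\min(\varrho(x_j),100\operatorname{diam}\Gamma_j)$, and rescale $\mathbb D(x_j,\varrho'_j)$ to the unit disk. Any limit of $f^p$ then fixes a continuum pointwise. Hence $f^p$ is $o(1)$-close to the identity on $\mathbb D(x_j,\varrho_j'/2)$. Since $J$ is nowhere dense, (2.1) gives $\operatorname{dist}(x_j,J)=o(1)$ and $\varrho'_j=o(1)$.

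Suppose first that $\operatorname{diam}\Gamma_j/\varrho(x_j)$ is below a sufficiently small absolute constant for one $j$. By (3.2), it is below $1/100$ for all $j$, and the single disk $\mathbb D(x_j,2\operatorname{diam}\Gamma_j)$ has the required properties. So we assume from now on that $\varrho_j'\asymp\varrho(x_j)$ for all $j$.

The *$i$-th round* is the set $\{x_j:ip\le j<(i+1)p\}$. Two rounds are *adjacent* if they contain points $z,z'$ with $|z-z'|\le\kappa\max(\varrho(z),\varrho(z'))$. We choose the constant $\kappa$ so small that, by (3.2), each point $z$ of either round is then within $\varrho(z)/100$ of the other round.

Let $i_0$ be the round of the given point. Having defined $i_k$, let $i_{k+1}+1$ be the first round adjacent to it, and stop when this is round $0$. Thus:

**(3.3)** No round $i\le i_{k+1}$ is adjacent to round $i_k$.

Choose $z_k$ in round $i_k$, starting with the given point, such that $|z_{k+1}-z_k|\le\varrho(z_k)/50$. The disks $E_k:=\mathbb D(z_k,\varrho(z_k)/10)$ have all the required properties except possibly the last, which we prove after reordering. Let
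$$n_k:=\#\{0\le l<p:\ |f^l(z_k)-z_k|\le\kappa\varrho(z_k)\}.$$

**Claim 1.** For each $n^*$ there is $N^*$ such that, for small $\varepsilon$, at most $N^*$ indices $k$ satisfy $n_k\le n^*$.

Suppose that $n_k\le n^*$. Rescale $\mathbb D(z_k,\varrho(z_k))$ to the unit disk and let $\varepsilon\to0$. The iterates counted by $n_k$ converge to univalent maps. Since $f^p\to\operatorname{id}$, their exponents may be added modulo $p$.

A limit that is close enough to the identity, in terms of $n^*$, equals the identity. Indeed, its first $n^*+1$ powers are also counted, so it has order at most $n^*$. The average of its powers is then an injective invariant function near $0$.

The exponents whose limit is the identity are the multiples of a divisor $q$ of $p$, with $p/q\le n^*$. By normality, there is a disk $E\subset\mathbb D(0,\kappa')$, with radius bounded below in terms of $n^*$, such that all other limits move $2E$ off itself. Here $\kappa'\ll\kappa$ is a constant, so the uncounted iterates also move $2E$ off itself.

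Thus $f^q$ is $o(1)$-close to the identity on $E$. The sets $E,\dots,f^{q-1}(E)$ are pairwise disjoint, as one sees by applying $f^{p-l}$ to $f^l(E)\cap f^{l'}(E)$. By (3.3), the sets belonging to different $k$ are disjoint too.

If there were many such $k$, then many would share the same $q$. Lemma 3.1 would show that $f^q$ is $o(1)$-close to the identity on some $\mathbb D(x_j,3\varrho(x_j))$. Then $f^p$ would be univalent on $\mathbb D(x_j,2\varrho(x_j))$, contrary to the definition of $\varrho$. △

**Claim 2.** There are $n^*$ and $L$ such that the following holds for small $\varepsilon$. If $n_k>n^*$ and $k$ is at least $L$ from both ends of the chain, then $n_{k'}\le n_k/2$ for some $k'$ with $|k'-k|\le L$.

Take a sequence of counterexamples with $\varepsilon\to0$ and $n^*,L\to\infty$. Renumber so that $k=0$, and rescale as before. Let $\Omega$ be the largest domain containing $0$ on which $f^p\to\operatorname{id}$ locally uniformly. Then $\varrho\to\operatorname{dist}(\cdot,\partial\Omega)$ on $\Omega$, so $\Omega\ne\mathbb C$.

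Moreover, $\Omega$ is not a once-punctured plane. A circle around the puncture would have tiny images by (3.2), and the puncture would be removable by (2.2). So $\Omega$ is hyperbolic.

Let $G$ be the set of limits of iterates $f^l$, $0\le l<p$, for which $f^l(0)$ converges to a point of $\Omega$. By (3.2) these limits are univalent. They map $\Omega$ into itself, because $f^l$ commutes with $f^p$, and $f^{p-l}$ provides the inverse. So $G$ is an abelian group of automorphisms of $\Omega$.

We show that $G$ is not discrete. Otherwise, the exponents $l$ for which $f^l$ lies in a small fixed neighborhood of the identity form a subgroup $H$ of $\mathbb Z/p$. All these iterates tend to the identity, and $\#H\to\infty$ since $n_0\to\infty$. Let $t:=|f^p(0)|$. By (ii), there is $l\in H$ with $|f^l(0)|/t\to\infty$. The differences
$$f^{(l+l')\bmod p}(0)-f^{l'}(0),\qquad l'\in H,$$
have sum zero. But each of them equals $(1+o(1))f^l(0)+O(t)$, a contradiction.

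Therefore $\Omega$ is conformally a disk, a punctured disk or an annulus, and $\overline G$ is a one-parameter group. Its orbit space is an interval. The points $z_k$, $k\in\mathbb Z$, converge to points $\zeta_k\in\Omega$, with consecutive ones at bounded hyperbolic distance. By (3.3), their $\overline G$-orbits do not accumulate in the orbit space. So they tend to an end of the interval as $k\to+\infty$, and also as $k\to-\infty$.

These two ends are different. Otherwise the orbit of some $\zeta_k$ lies between the orbits of $\zeta_{k'}$ and $\zeta_{k''}$, with $k',k''<k$. Follow the rounds $i_k,i_k-1,\dots$ in turn. Each lies within $o(1)$ of the preceding one, and each is invariant under any fixed element of $G$ up to an error $o(1)$. By (3.3), none of them comes close to the two bounding orbits. Inductively, each has a point in a fixed compact set between these orbits. Hence all later $\zeta$'s are trapped between them, a contradiction.

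For each of the one-parameter groups in question, the set $\{\alpha\in G:\operatorname{dist}_\Omega(z,\alpha(z))\le1\}$ shrinks to the identity as $z$ tends to at least one of the two ends. So, for suitable $k$, all iterates counted by $n_k$ lie in a prescribed neighborhood of the identity. Compose them with each of two distinct elements of $G$ that move $0$ by less than $\kappa/2$. This gives $n_0\ge2n_k$, a contradiction. △

By the two claims, every $k$ with $n_k\le2^i$ is within $L(i+1)$ of an end of the chain or of one of $N^*$ indices. Thus there are at most $Ci$ such $k$, for every $i\ge1$.

Suppose that $f^m(E_k)$ contains a disk of radius $\eta$ lying in $F$. Then $E_k$ contains a point at distance $\gtrsim\eta\varrho(z_k)$ from $J$. Its images under the $n_k$ counted iterates have the same property, and lie within $C\varrho(z_k)$ of $z_k$. By (2.1), their mutual distances are $\gtrsim\eta\varrho(z_k)$. Hence $\eta\lesssim n_k^{-1/2}$.

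Logarithmic porosity now gives $\operatorname{diam}f^m(E_k)\lesssim(1+\log n_k)^{-\beta}$. Ordering the disks by increasing $n_k$ completes the proof. ∎

## 4. The complexity of an orbit

Fix a disk $D=\mathbb D(\omega,\sigma)$ with $\omega\in J$ and $2D\subset X$. A *branch of depth $m$* is a univalent branch of $f^{-m}$ on $2D$. Distinct branches of the same depth have disjoint images.

**Theorem 4.1 (Complexity of orbits).** *There is $C=C(f,D)$ with the following property. Let $x_0,\dots,x_n$ be an orbit such that $f^n$ is univalent on a disk $\mathbb D(x_0,r)\subset F$, where $r<1/10$. Then, for every $m\ge1$, the orbit meets $\phi(\frac12D)$ for at most $(m\log1/r)^C$ branches $\phi$ of depth $m$.*

Let $\mathcal W$ be the set of these branches. For $\phi\in\mathcal W$, define $\psi_\phi:=\sigma-|f^m-\omega|$ on $\phi(D)$, and $\psi_\phi:=0$ elsewhere. Set $s_\phi(k):=\max_{j\le k}\psi_\phi(x_j)$ and $s_\phi(-1):=0$. The *advance* of an interval of times is
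$$\operatorname{adv}[a,b]:=\Bigl(\sum_{\phi\in\mathcal W}\bigl(s_\phi(b)-s_\phi(a-1)\bigr)^2\Bigr)^{1/2}.$$
It is monotone and subadditive, and a single time has advance at most $\sigma$.

Write $P_k:=\{x_0,\dots,x_k\}$ and $R_j:=R_{P_j}(x_j)$. An interval $[a,b]$ is *regular* if there are Jordan domains $U_a,\dots,U_b$, each mapped conformally onto the next by $f$, with
$$\mathbb D(x_j,cR_j)\subset U_j\subset\mathbb D\bigl(x_j,R_{P_b}(x_j)/4\bigr).$$
Here $c$ is the constant provided by the next lemma. The $U_j$ are then disjoint, and for $a\le j\le k\le b$ we have
$$R_{P_k}(x_j)\asymp R_j,\qquad R_k\asymp R_j|Df^{k-j}(x_j)|,\qquad\sum_{i=a}^bR_i^2\lesssim1. \tag{4.1}$$

**Lemma 4.2 (Regular intervals).** *The interval $[0,n]$ is a union of $O(\log1/r)$ regular intervals.*

*Proof.* Fix a small $\theta'$, and $\theta$ as in Proposition 2.4. Let $V_j$ be the pullback of $\mathbb D(x_j,\theta R_j)$ to $x_0$, and $v_j:=\operatorname{dist}(x_0,\partial V_j)$. By (2.1) and Koebe's theorem, $R_j\gtrsim r|Df^j(x_0)|$. Hence $r\lesssim v_j\lesssim1$.

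Working backwards from $n$, divide $[0,n]$ into maximal intervals $[a,b]$ on which $v_j\le2v_b$. There are $O(\log1/r)$ of them.

On such an interval, let $U_j$ be the pullbacks of $\mathbb D(x_b,\theta R_b)$. Then $U_j$ contains $f^j(\mathbb D(x_0,v_j/2))$. This set contains $\mathbb D(x_j,cR_j)$, because $f^j$ has bounded degree on $V_j$. It remains to cut the interval at the at most $2d-2$ times when $U_j$ contains a critical point. ∎

**Lemma 4.3 (Intervals attached to the past).** *Suppose that $I$ and $I+m$ lie in one regular interval. Assume that for each $j\in I$ there is $\pi(j)<j$ with $|x_j-x_{\pi(j)}|\le KR_j$. Assume also that every sum $R_j+R_{\pi(j)}+\dots+R_{\pi^i(j)}$ with indices in $I$ is at most $K$ times its largest term. Then $\operatorname{adv}I\le C(K)$.*

*Proof.* Given $\phi$, start from a time in $I$ that maximizes $\psi_\phi$. Apply $\pi$ until the time leaves $I$ or the point leaves $\phi(D)$. On $\phi(D)$, the values of $|Df^m|$ are comparable. So (4.1) shows that $s_\phi$ increases over $I$ by at most $CK^2R_{j+m}$, for some $j\in I$ with $x_j\in\phi(D)$. These times $j$ are distinct for distinct $\phi$. Now use the last part of (4.1). ∎

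**Proposition 4.4.** *Every regular interval has advance $O(M)$, where $M:=m+(\#\mathcal W)^{1/(2\beta)}$.*

*Proof.* Suppose that there is a sequence of regular intervals $I_0$ with $\operatorname{adv}I_0/M\to\infty$; the orbits and the depths $m$ may vary. We discard the last $m$ times of $I_0$, so that Lemma 4.3 is available.

*Step 1: good intervals.* Choose $y_j\in U_j$ at hyperbolic distance one from $x_j$ in $U_j$, with $f(y_j)=y_{j+1}$. Let $a_0:=\min I_0$. For $j\le k$ in $I_0$, the quantity
$$\Phi_k(j):=\log\bigl(R_{a_0}\,\rho_{P_k}(y_j)\,|Df^{j-a_0}(y_{a_0})|\bigr)$$
is uniformly bounded by (4.1), and it increases with $k$. With $e$, $g$ and $u$ defined for $P_k$,
$$\Phi_k(j+1)-\Phi_k(j)=g(y_j)-u(y_{j+1}).$$

Call an interval $I\subset[a_0,k]$ *$\varepsilon$-good for $k$* if
$$\sum_{j\in I}\bigl(e(x_j)+g(y_j)+R_j^2\bigr)\le\varepsilon .$$
Remove the boundedly many times at which Lemma 2.3(a) does not apply. On each remaining interval the losses have bounded sum. Hence so do the gains, apart from the last one. Thus $[a_0,k]$ is a union of at most $C(\varepsilon)$ good intervals and single times.

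Let $B_j(\Lambda)$ be the hyperbolic disk of $Y_{P_k}$ of radius $\Lambda$ around $y_j$.

**Claim.** Let $I$ be $\varepsilon$-good for $k$. For fixed $\Lambda$, the following hold as $\varepsilon\to0$, uniformly for $j\le j'$ in $I$.

(a) The map $f^{j'-j}$ is injective on $B_j(\Lambda)$, with hyperbolic derivative $1+o(1)$.

(b) If $q\ge0$, $j'+q\in I$ and $y_{j'+q}\in B_{j'}(\Lambda)$, then $y_{j+q}\in B_j(2\Lambda)$.

By Lemma 2.2, the suprema of gain and loss on the disks $B_i(4\Lambda+1)$, $i\in I$, have sum $o(1)$. This gives the estimate on the derivative. It also shows that paths in these disks can be pulled back with almost no change in length.

Next suppose that $z\in B_i(4\Lambda)$ and $f(z)=y_{i'+1}$, where $i,i',i'+1\in I$. We claim that $z=y_{i'}$. Otherwise $z$ lies in a component $U'\ne U_{i'}$ of $f^{-1}(U_{i'+1})$. By Lemma 2.3(a), $U'$ is mapped conformally and lies in $Y_{P_k}$. So it contains a preimage of $x_{i'+1}$ within hyperbolic distance one of $z$. The gain is infinite at that point, a contradiction.

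Part (b) follows by pulling back a geodesic step by step. For injectivity it suffices to consider one step. If $f(z)=f(z')$, join $z$ to $y_j$ and lift the image path from $z'$. The lift must end at $y_j$, so $z'=z$. △

*Step 2: removing the distant future.* Fix $\varepsilon$ and start with $k'=\max I_0$. Make the following choices.

- Let $I$ be an interval that is $\varepsilon$-good for $k'$, with the largest advance in the decomposition above.
- Let $I'\subset I$ have length at most $\varepsilon|I|$ and the largest possible advance.
- Split $I'$ at a time $k$ into a first part $I^-$, ending at $k$, and a second part $I^+$, each with advance at least $\frac12\operatorname{adv}I'-\sigma$.

If $\Phi_k<\Phi_{k'}-\varepsilon$ throughout $I^-$, repeat these choices inside $I^-$, with $k$ in place of $k'$. Since $\Phi$ is bounded, this stops after $O(1/\varepsilon)$ repetitions.

Letting $\varepsilon\to0$ slowly along our sequence, we obtain intervals $I=[a,b]\supset I'=I^-\cup I^+$ and times $k\le k'$ such that:

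- $I$ is $o(1)$-good for $k'$, and $|I'|=o(|I|)$;
- $\operatorname{adv}I^+/M\to\infty$;
- $\rho_{P_{k'}}(y_{j_0})/\rho_{P_k}(y_{j_0})\to1$ for some $j_0\in I^-$.

*Step 3: the limit surface.* Rescale by $z\mapsto(z-x_a)/R_a$. The pointed domains $(Y_{P_{k'}},y_a)$ converge, in the sense of Carathéodory, to a hyperbolic domain $Y\subset\mathbb C$. Their universal covering maps converge as well [H].

Consider the iterates $f^q$ with $0\le q=o(|I|)$ for which the hyperbolic distance from $y_a$ to $y_{a+q}$ stays bounded. By part (a) of the Claim, their limits are injective local isometries of $Y$, and hence automorphisms. By (a) and (b), these limits and their inverses form an abelian group $G$. The points $y_j$ are uniformly separated. So $G$ is discrete, and $q\geq1$ never gives the identity.

We show that $Y/G$ has finite area. Otherwise there is a compact set $A\subset Y$ of area greater than $C_0+2$ that is disjoint from its nontrivial translates. Regard $A$ as a subset of the approximating domains, and set $A_j:=f^{j-a}(A)$.

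The sets $A_j$, $j\in I'$, are pairwise disjoint. Indeed, suppose that $A_j$ meets $A_{j+q}$. By (b), $f^q$ converges to an element of $G$. By the injectivity in (a), this element does not move $A$ off itself.

By Lemma 2.2 and the choice of $j_0$, we have $\operatorname{area}_{P_k}(A_{j_0})\ge C_0+1$. Lemma 2.3(b) gives $\operatorname{area}_{P_k}(A_j)\ge1$ for every $j\in I^+$. Since $A_j\subset\mathbb D(x_j,CR_j)$, some point of $P_k$ must lie within $KR_j$ of $x_j$, where $K$ depends only on $A$. (The set $Z$ plays no role, because $R_j\to0$.) By Lemma 4.3, the advance of $I^+$ is bounded. This is a contradiction.

So, away from the fixed points of elements of $G$, the domain $Y$ is an abelian cover of a compact surface with finitely many punctures. An abelian cover of a recurrent surface carries no nonconstant bounded harmonic function [LS]. Hence $\hat{\mathbb C}\setminus Y$ is totally disconnected, and every bounded set is surrounded by a Jordan curve in $Y$.

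By (a), the maps $f^{j-a}$, $j\in I$, are injective on such a curve, and its images are tiny. By (2.2) and the argument principle, they are univalent inside it. Using (4.1), we conclude:

**(4.2)** For every fixed $K$, eventually $f^{j'-j}$ is univalent on $\mathbb D(x_j,KR_j)$ for all $j\le j'$ in $I$.

*Step 4: a period.* Let $x_{a-p}$ be a nearest earlier point to $x_a$. By (4.1) and (4.2), $|x_j-x_{j-p}|\asymp R_j$ for all $j\in I$. Set $\lambda_j:=Df^p(x_{j-p})$. Then
$$\frac{\lambda_j}{\lambda_a}=\frac{Df^{j-a}(x_a)}{Df^{j-a}(x_{a-p})}\to1$$
uniformly on $I$. So, whenever $j$ and $j+p$ lie in $I$,
$$x_{j+p}-x_j=(1+o(1))\,\lambda_a\,(x_j-x_{j-p}). \tag{4.3}$$

We apply Lemma 4.3 with $\pi(j)=j-p$. It bounds the advance of any part of $I$ of length $O(p)$. Hence the largest $N$ with $a+(N+3)p+m\le b$ tends to infinity.

If $|\lambda_a|\not\to1$, then the sums in Lemma 4.3 are geometric, and $\operatorname{adv}I$ is bounded. If $\lambda_a\to\lambda\ne1$ with $|\lambda|=1$, then $1+\lambda+\dots+\lambda^{q-1}$ is arbitrarily small for suitable fixed $q$. By (4.3), the point $x_{a+qp}$ would then lie in $U_a$, which is impossible. Thus $\lambda_a\to1$.

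So Proposition 3.2 applies to the orbit starting at $x_a$. Moreover, the interval $I^*:=[a+p,a+Np)$ satisfies $\operatorname{adv}I^*/M\to\infty$.

*Step 5: the drift.* Some $x_j$ with $j\in I^*$ lies in a set $\phi(D)$. Suppose that $p\le m$. Then $f^{m-p}\circ\phi$ is a branch of $f^{-p}$ on $2D$. At $x_{j+m}\in D$, its displacement tends to $0$ and its derivative tends to $1$. Since $D$ meets $J$, branches of unbounded depth have only constant limits. So $p$ is bounded, and $f$ has a parabolic cycle, contrary to assumption. Hence $p>m$.

For each $\phi\in\mathcal W$, apply Proposition 3.2 to a time in $I^*$ that maximizes $\psi_\phi$. Keep those disks $E_k$ that meet $\phi(D)$. They satisfy $f^p(E_k)\subset2E_k\subset\phi(2D)$. As $p>m$, the sets $f^m(E_k)$ belonging to different $\phi$ are therefore disjoint.

Let $d_\phi$ be the largest diameter of these sets for a given $\phi$. The sets have bounded shape, so $\sum_\phi d_\phi^2\lesssim1$. The increase of $s_\phi$ over $I^*$ is at most
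$$\sum_k\min(d_\phi,Ck^{-\beta})\lesssim d_\phi^{1-1/\beta}.$$
By Hölder's inequality, $\operatorname{adv}I^*\lesssim(\#\mathcal W)^{1/(2\beta)}\le M$. This contradiction completes the proof. ∎

*Proof of Theorem 4.1.* We have $s_\phi(n)\ge\sigma/2$ for all $\phi\in\mathcal W$. By Lemma 4.2 and Proposition 4.4,
$$(\#\mathcal W)^{1/2}\lesssim\operatorname{adv}[0,n]\lesssim\log(1/r)\,\bigl(m+(\#\mathcal W)^{1/(2\beta)}\bigr).$$
Since $\beta>1$, the theorem follows. ∎

## 5. Proof of Theorem 1.4

The number $\delta=\dim_{\rm hyp}(f)$ is the least exponent of a conformal measure on $J$ ([DU, P1]; see also [McM]). Let $\mu$ be a $\delta$-conformal probability measure. It gives positive mass to every open set that meets $J$.

### A tree of preimages

Let $W$ be the immediate basin of an attracting fixed point, and let $d_0\ge2$ be the degree of $f$ on $W$. Fix $l$ with
$$\sum_{i\ge l}(2d-2)\,d_0^{-i}<\tfrac14 .$$
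Choose $D=\mathbb D(\omega,\sigma)$, with $\omega\in\partial W$, such that $2D\subset X$ and $2D$ contains no critical value of $f^l$. Let $D':=\theta_0D$, where $\theta_0$ is a small constant depending only on $f$, specified below. Fix a *base point* $z_*\in W\cap\frac12D'$.

If $f^n(x)=z_*$, set $r(x):=1/|Df^n(x)|$. For a suitable $c$, the disks $\mathbb D(x,cr(x))$ lie in $F$ and are pairwise disjoint, and $f^n$ is univalent on $\mathbb D(x,cr(x))$.

We use a geometric coding tree, as in [PZ]. Join $z_*$ to its $d_0$ preimages in $W$ by paths in $W$ that avoid the closure of the postcritical set. Lifting these paths by $f^n$ from $x$, we reach points $x^1,\dots,x^{d_0}$. By Koebe's theorem,
$$r(x^i)\asymp r(x),\qquad|x^i-x|\lesssim r(x). \tag{5.1}$$
Define $x^w$ for words $w$ by $x^{wi}:=(x^w)^i$. For words of length $m$, the points $z_*^w$ are the $d_0^m$ preimages of $z_*$ under $f^m$ in $W$, and $f^n(x^w)=z_*^w$.

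Call $w$ *admissible* if $z_*\mapsto z_*^w$ extends to a branch $\phi_w$ of depth $m$. At each depth $i$, at most $2d-2$ univalent pullbacks of $2D$ contain a critical value, and none does for $i<l$. So at least three quarters of the words are admissible. This count goes back to [L].

**Proposition 5.1 (Conformal measure near a hole).** *There is $C$ with the following property. If $x$ is an iterated preimage of $z_*$ and $r=r(x)$ is small, then*
$$\mu\bigl(\mathbb D(x,r\ell)\bigr)\ge r^\delta/\ell,\qquad\text{where }\ell:=(\log1/r)^C.$$

*Proof.* Let $f^n(x)=z_*$. An admissible word $w$ of length $m$ is *returning* if $f^j(x^w)\in\phi_w(\frac14D)$ for some $j<n$.

**Claim.** For a suitable $m=O(\log\log1/r)$, some admissible word is not returning.

Suppose that all of them return. For each, choose such a time $j=j(w)$ and set $\zeta_w:=f^{j+m}(x^w)\in\frac14D$. Then $f^q(\zeta_w)=z_*$, where $q=n-j\geq1$.

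The point $\zeta_w$ determines $w$. If $q\ge m$, this holds because $z_*^w=f^{q-m}(\zeta_w)$. If $q<m$, write $\phi_i:=f^{m-i}\circ\phi_w$. Then $\phi_q(z_*)=\zeta_w$ determines $\phi_1,\dots,\phi_q$. The relations $\phi_{q+i}(z_*)=\phi_i(\zeta_w)$ determine the others.

Let $k<m$, and let $C_1$ be a large constant. At most $O(C_1^{2k})$ preimages $\zeta\in D$ of $z_*$ satisfy $r(\zeta)\ge C_1^{-k}$. Take $m=C_2k$ with $C_2$ large. Then at least half of all words are admissible and satisfy $r(\zeta_w)<C_1^{-k}$.

Hence there is a set of at least $d_0^k/2$ such words that share their first $m-k$ letters. Fix one of them, $w'$. For every $w$ in the set, with $j=j(w)$, (5.1) gives
$$|f^j(x^{w'})-f^j(x^w)|\le C^k\,r(f^j(x^w))\lesssim C^k\,r(\zeta_w)\,|\phi_w'(\omega)| .$$
If $C_1$ is large enough, it follows that $f^j(x^{w'})\in\phi_w(\frac12D)$.

Theorem 4.1, applied to the orbit of $x^{w'}$, now gives
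$$d_0^k/2\le\bigl(m\log(C^m/r)\bigr)^C.$$
This fails when $k$ is a large multiple of $\log\log1/r$. △

Let $w$ be as in the Claim. The point $z_*^w$ is at distance $\gtrsim\sigma|\phi_w'(\omega)|$ from all earlier points of the orbit of $x^w$. If $\theta_0$ is small, then $\phi_w(D')$ lies in the disk to which Proposition 2.4 applies. So $x^w$ has a simply connected neighborhood $U$ that $f^{n+m}$ maps onto $D'$ with bounded degree.

By Koebe's theorem and the Schwarz lemma, $\operatorname{dist}(x^w,\partial U)\asymp r(x^w)$. Let $U'\ni x^w$ be the pullback of $\frac34D'$. It has bounded hyperbolic diameter in $U$. Hence $\operatorname{diam}U'\lesssim r(x^w)$, and $|Df^{n+m}|\lesssim1/r(x^w)$ on $U'$. Therefore
$$\mu(\tfrac34D')\le\int_{U'}|Df^{n+m}|^\delta\,d\mu\lesssim r(x^w)^{-\delta}\mu(U').$$
By (5.1), we have $r(x^w)\ge C^{-m}r$ and $U'\subset\mathbb D(x,C^mr)$. This proves the proposition. ∎

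### Conclusion

Choose a base point in each of the finitely many immediate basins. Consider the preimages $x$ of one base point with $r\le r(x)\le2r$. The disks $\mathbb D(x,cr)$ are disjoint, so the disks $\mathbb D(x,2r\ell)$ overlap at most $O(\ell^2)$ times. Proposition 5.1 gives, for small $r$,
$$\#\{x:r\le r(x)\le2r\}\le r^{-\delta}(\log1/r)^C. \tag{5.2}$$

So the Poincaré series converges for every $t>\delta$ at the base points, and hence at their preimages. Every Fatou component contains such a preimage. By Koebe's theorem, the series converges at every point of $F$ outside the closure of the postcritical set. Conversely, there is a conformal measure of exponent $\delta(f,z)$ [Su], so $\delta(f,z)\ge\delta$. This proves (a).

Let $z\in X\cap F$, and let $f^n(z)\in X_0$ be its last iterate in $X$. Since $X_0$ is compact, $f^n(z)$ can be joined to one of finitely many preimages of the base points by a path along which all inverse branches have bounded distortion. Lifting this path gives a preimage $x$ of a base point with
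$$|z-x|\lesssim r(x)\asymp|Df^n(z)|^{-1}\lesssim\operatorname{dist}(z,J).$$
Thus the set in (b) is covered by the disks $\mathbb D(x,Cr(x))$ with $r(x)\lesssim\eta$. If $\delta<2$, summing their areas by means of (5.2) proves (b). If $\delta=2$, there is nothing to prove.

Finally, if $J$ has zero area, then (b) bounds the area of the whole $\eta$-neighborhood of $J$. Hence $\overline{\dim}_{\rm M}J\le\delta$, and (c) follows from (1.1). ∎
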